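# Quantifying virtual specialness of cubulated hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an effective form of Agol's theorem. A hyperbolic group acting properly and cocompactly on a $d$-dimensional CAT(0) cube complex has a special subgroup whose index is at most a $d$-fold iterated tower function of the size of the action and the hyperbolicity constant. For VH complexes, and for foldable complexes of fixed dimension, a tower of bounded height suffices. The argument is a new, self-contained proof of Agol's theorem, which uses neither Dehn filling, the malnormal special quotient theorem, nor the quasiconvex hierarchy theorem. It makes the exponent in the separability bounds of Hagen and Patel explicit.

## Introduction

Agol's theorem [Ag] says that a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex has a finite-index subgroup that is special in the sense of Haglund and Wise [HW1]. It implies that these groups are linear and that their quasiconvex subgroups are separable, and it completed the proofs of the virtual Haken and virtual fibering conjectures.

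Once a special subgroup is given, much of this can be quantified. Bou-Rabee, Hagen and Patel did so for residual finiteness [BHP], and Hagen and Patel for separability [HP]. The latter separate an element from a quasiconvex subgroup in index polynomial in its length, but the degree of the polynomial depends on the index of the special subgroup. Agol's proof gives no estimate for that index, as DeBlois, Miller and Patel point out [DMP]. It takes a weak limit of measures, and it relies on repeated Dehn filling and on the theorems of Wise [Wi] and Haglund–Wise [HW2].

We bound the index in general. Put $\exp(x)=2^x$, $\mathrm{Tow}(0)=1$ and $\mathrm{Tow}(x+1)=2^{\mathrm{Tow}(x)}$, and write $f^{(i)}$ for the $i$-th iterate of $f$. An action on a cube complex has *size at most $n$* if there are at most $n$ orbits of cubes and every cube stabilizer has order at most $n$. A cube complex is *$\delta$-hyperbolic*, for an integer $\delta\ge1$, if geodesic triangles in its 1-skeleton are $\delta$-slim.

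**Theorem A.** *There is an absolute constant $c$ with the following property. Let $G$ act with size at most $n$ on a $\delta$-hyperbolic CAT(0) cube complex $X$ of dimension $d\geq 1$.*

1. *There is a subgroup $G'\le G$ acting freely on $X$, with $G'\backslash X$ special, such that*
$$[G:G']\le \mathrm{Tow}^{(d)}(n+\delta+c).$$
2. *If the hyperplanes of $X$ have a $G$-invariant colouring with $p$ colours in which crossing hyperplanes have different colours, then one can take $[G:G']\le\exp^{(cp^2)}(n+\delta)$.*

Part (2) applies to VH square complexes with $p=2$, and to complexes that fold onto a $d$-cube with $p=d$.

**Corollary B.** *Let $Y$ be a compact connected nonpositively curved cube complex of dimension $d\ge1$, with $n$ cubes and $\delta$-hyperbolic universal cover. Put $J=\mathrm{Tow}^{(d)}(n+\delta+c+2)$. Then $Y$ has a regular special cover of degree at most $J$, and $\pi_1Y$ embeds in $\mathrm{GL}_J(\mathbb Z)$.*

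**Corollary C.** *With $Y$ and $J$ as above, let $Z\to Y$ be a based local isometry from a compact connected complex with $z$ vertices. If $g\in\pi_1Y-\pi_1Z$ is represented by a loop of length $l$, then some subgroup of index at most $(2Jz(l+1))^{3J}$ contains $\pi_1Z$ but not $g$.*

Explicit special covers were known for particular families, with far smaller bounds. These include Bianchi groups [Ch], certain other arithmetic Kleinian groups [DMP], and complexes dual to pairs of curves on a surface [APT]. We know of no earlier explicit bound, or even a primitive recursive one, valid for all cubulated hyperbolic groups. We do not expect our bounds to be sharp, and we do not know whether an elementary bound holds in (1).

**Remark D** (Method). From Agol [Ag] (see also [Sh1]) we take the induction on dimension, and the idea of regluing hyperplanes in order of colour, each remembering the data of lower-coloured ones. Three steps are different.

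- Instead of making all hyperplanes compact by Dehn filling, we close up finitely many layers of hyperplanes around a given one. This uses canonical completion, in Shepherd's "imitator" form [Sh2], and a convex combination argument in the spirit of [Gi, BC]. The cost of canonical completion is linear, as in [BHP, HP], so the layers grow only doubly exponentially.
- Instead of an invariant measure, we use the colour reduction of Cole–Vishkin [CV] and Goldberg–Plotkin–Shannon [GPS] from distributed computing. Three rounds of it beat doubly exponential growth. So the estimates are needed even for the qualitative conclusion.
- The gluing preserves a special labelling throughout, so no combination theorem for special complexes is required.

Section 1 contains the cubical geometry we need. Section 2 deduces the corollaries, and Section 3 proves Theorem A.

## 1. Background

### 1.1. Convexity and gates

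Let $X$ be a CAT(0) cube complex of dimension $d$. Distances are measured in $X^{(1)}$. The carrier of a hyperplane $W$ is $\mathcal N(W)$, and the distance to $W$ means the distance to $\mathcal N(W)$. Distinct hyperplanes *touch* if their carriers meet, and *osculate* if they touch without crossing. For a convex subcomplex $Y$, let $\mathfrak g_Y$ be the gate map, and let $Y^{+r}$ be the convex hull of the $r$-neighbourhood of $Y$.

We use the following standard facts about convex subcomplexes $Y,Y'$; see [BHS, §2].

- The distance $\operatorname{dist}(Y,Y')$ is the number of hyperplanes separating $Y$ from $Y'$.
- The map $\mathfrak g_Y$ is 1-Lipschitz. The hyperplanes crossing $\mathfrak g_Y(Y')$ are those crossing both $Y$ and $Y'$, and $\mathfrak g_Y(Y')=Y\cap Y'$ if this is nonempty.
- The gate maps identify $\mathfrak g_Y(Y')$ with $\mathfrak g_{Y'}(Y)$, preserving dual hyperplanes and moving each vertex by $\operatorname{dist}(Y,Y')$.
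- (Helly) Finitely many pairwise intersecting convex subcomplexes or hyperplanes have a common point.
- Among any $a$ hyperplanes separating two given vertices, at least $a/d$ are pairwise disjoint, by Dilworth's theorem. Hence $Y^{+r}$ lies within $dr$ of $Y$.

### 1.2. Thinness

Call a set of hyperplanes *aligned* if all its members separate one fixed pair of vertices. Say that $X$ is *$\theta$-thin*, for an integer $\theta\ge\max(10,d)$, if $\min(|\mathcal A|,|\mathcal B|)\le\theta$ whenever $\mathcal A,\mathcal B$ are aligned and each member of $\mathcal A$ crosses each member of $\mathcal B$. Hyperplanes of a $\theta$-thin complex are $\theta$-thin. This is a familiar form of hyperbolicity [Ha, Ge].

**Lemma 1.1.** *If $X$ is $\delta$-hyperbolic and $d\geq1$, then $X$ is $10d\delta$-thin.*

*Proof.* Otherwise $\mathcal A$ and $\mathcal B$ contain chains of $4\delta+2$ disjoint hyperplanes. Let $A^\pm,B^\pm$ be the outermost halfspaces of these chains. Vertices in the four sets $A^\pm\cap B^\pm$ span a geodesic quadrilateral with sides in $A^-,B^+,A^+,B^-$. The side in $A^-$ has a vertex at distance at least $2\delta+1$ from the other three sides, which is impossible. ∎

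**Lemma 1.2.** *Let $X$ be $\theta$-thin, let $Y,Y'$ be convex, and let $y$ be a vertex.*

1. *If $\operatorname{dist}(Y,Y')>\theta$, then $\mathfrak g_Y(Y')$ has diameter at most $\theta$.*
2. *Either at most $\theta$ hyperplanes separate $y$ from $Y$ and cross $Y'$, or at most $\theta$ separate $y$ from $Y'$ and cross $Y$.*
3. *The convex hull of $Y\cup Y'$ lies within $\operatorname{dist}(Y,Y')+\theta$ of $Y\cup Y'$.*

*Proof.* A hyperplane crossing $Y$ and $Y'$ crosses every hyperplane separating them, which gives (1). In (2), a hyperplane of the first kind and one of the second determine four nonempty quarter-spaces, so they cross. If $y$ is in the hull, a hyperplane separating $y$ from one of $Y,Y'$ either crosses the other or separates $Y$ from $Y'$. So (3) follows from (2). ∎

**Lemma 1.3.** *Let $X$ be $\theta$-thin. Assign a convex subcomplex $Y_v$ to each vertex $v$ of a tree, so that adjacent vertices receive intersecting subcomplexes and vertices at distance two receive subcomplexes more than $5\theta$ apart. Let $Y_0,\dots,Y_l$ be the subcomplexes along a geodesic of the tree, and let $0<i<l$.*

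1. *All but at most $2\theta$ of the hyperplanes separating $Y_{i-1}$ from $Y_{i+1}$ separate $\bigcup_{j<i}Y_j$ from $\bigcup_{j>i}Y_j$. Call these the* separators *at $i$.*
2. *For every convex $K$, we have $\operatorname{dist}(K,Y_i)\le\max\{\operatorname{dist}(K,Y_0),\operatorname{dist}(K,Y_l)\}+\theta$.*
3. *The convex hull of $\bigcup_vY_v$ lies within $2\theta^2$ of $\bigcup_vY_v$.*

*Proof.* (1) Let $\mathcal S_i$ be the set of hyperplanes separating $Y_{i-1}$ from $Y_{i+1}$. They all cross $Y_i$. We show by descending induction on $i$ that at most $\theta$ of them cross some $Y_j$ with $j>i$. Such a hyperplane has $j\ge i+2$, so it crosses every member of $\mathcal S_{i+1}$ that separates $Y_i$ from $\bigcup_{j\ge i+2}Y_j$. By induction there are more than $4\theta$ of those, and thinness applies. The same argument handles $j<i$.

(2) There are more than $3\theta$ separators at $i$. By symmetry, assume that more than $\theta$ of them have a vertex of $K$ on the same side as $Y_l$. A hyperplane separating $K$ from $Y_i$, but not from $Y_0$, crosses all of these. So there are at most $\theta$ such hyperplanes.

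(3) Let $y$ be a vertex of the hull outside the union, and let $Y_0$ be a nearest $Y_v$. Choose a chain $\mathcal A$ of at least $\operatorname{dist}(y,Y_0)/d$ disjoint hyperplanes separating $y$ from $Y_0$. Some $Y_l$ has a vertex on the $y$-side of all of $\mathcal A$; let $Y_0,\dots,Y_l$ be the geodesic to it.

Since $\operatorname{dist}(y,Y_1)\ge\operatorname{dist}(y,Y_0)$, Lemma 1.2(2) shows that at most $\theta$ hyperplanes separate $y$ from $Y_0$ and cross $Y_1$. If $l=1$, this gives $|\mathcal A|\le\theta$. If $l\ge2$, it shows that more than $\theta$ separators at $1$ separate $y$ from $Y_l$. Each member of $\mathcal A$ not crossing $Y_1$ crosses all of these. Hence $|\mathcal A|\le2\theta$. ∎

### 1.3. Special labellings and canonical completion

Let $\Delta$ be a simplicial graph and $C(\Delta)$ its right-angled Coxeter group. A *special labelling* of a CAT(0) cube complex $Y$ assigns a vertex of $\Delta$ to each hyperplane, so that crossing hyperplanes have adjacent labels and osculating hyperplanes have distinct, nonadjacent labels. Edges inherit the labels of their hyperplanes. The product $w(x,y)\in C(\Delta)$ of the labels along a path from $x$ to $y$ does not depend on the path.

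A group $H$ is *special on $Y$* if it acts freely on vertices, never exchanges the two sides of a hyperplane, and preserves a special labelling. The last condition says that touching hyperplanes lie in different orbits, and that no translate of $V$ crosses $U$ when $U,V$ osculate; one may then label hyperplanes by their orbits. Such a group acts freely and is torsion-free, and $H\backslash Y$ is special in the sense of [HW1]. Subgroups of $H$ are also special on $Y$.

Call a $\Delta$-labelled graph *square-complete* if the edges at each vertex have distinct labels, and any two of them with adjacent labels $a,b$ lie on a 4-cycle labelled $abab$. Then $C(\Delta)$ acts on its vertices on the right: a generator moves a vertex along the edge with that label if there is one, and otherwise fixes it. Indeed, for adjacent $a,b$, each component of the $\{a,b\}$-labelled subgraph is a vertex, an edge or a 4-cycle. This *completion action* commutes with label-preserving automorphisms. The 1-skeleton of a convex subcomplex of a specially labelled complex is square-complete.

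The next lemma is the canonical completion and retraction of [HW1], presented as in [Sh2].

**Lemma 1.4.** *Let $H$ be special on $Y$. Let $L\le H$ stabilize a convex subcomplex $P$, with $p$ orbits of vertices. There are a subgroup $B$ with $L\le B\le H$ and $[H:B]\le p$, a retraction $\rho:B\to L$, and a retraction $r:Y^{(0)}\to P^{(0)}$, such that:*

1. *$r(by)=\rho(b)r(y)$ for $b\in B$;*
2. *$r$ maps each edge to a vertex or to an edge with the same label;*
3. *if $U$ crosses $P$, then $r$ maps edges dual to $U$ to edges dual to $U$;*
4. *$bP\cap P=\emptyset$ for $b\in B-L$.*

*Proof.* Fix a vertex $x\in P$ and put $r(y)=x\cdot w(x,y)$, using the completion action on $P$. This is a retraction satisfying (2). Through the homomorphism $h\mapsto w(x,hx)$, the group $H$ acts on $L\backslash P^{(0)}$. Let $B$ be the stabilizer of $Lx$, and define $\rho$ by $r(bx)=\rho(b)x$. Since $w(x,by)=w(x,bx)w(x,y)$, we get (1), and $\rho$ is a homomorphism.

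If one side of a square maps to an edge, then the opposite side maps to the same edge or a parallel one. This gives (3). Finally, if $y,by\in P$, then $by=r(by)=\rho(b)y$, so $b\in L$. ∎

## 2. Consequences of Theorem A

*Proof of Corollary B.* Theorem A gives a special subgroup $G'\le\pi_1Y$ of index at most $J_0=\mathrm{Tow}^{(d)}(n+\delta+c)$, and $J\ge\exp^{(2)}(J_0)$. The normal core of $G'$ has index at most $J_0!\le J$.

Label hyperplanes by their $G'$-orbits, of which there are at most $nJ_0$. The homomorphism $h\mapsto w(x,hx)$ is injective, because $x\cdot w(x,hx)=hx$. The Tits representation therefore embeds $G'$ in $\mathrm{GL}_{nJ_0}(\mathbb Z)$. The induced representation of $\pi_1Y$ is faithful, of dimension at most $nJ_0^2\le J$. ∎

*Proof of Corollary C.* We use the main theorem of [HP], combined with canonical completion as in that paper. It says that, given a based local isometry from a compact complex $Z'$ to a compact special complex, a loop of length $l'$ outside $\pi_1Z'$ is separated from $\pi_1Z'$ in index at most $|Z'^{(0)}|(l'+1)$. The passage to a finite extension also follows [HP].

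Let $Q=\pi_1Z$, and let $G'$ be a normal special subgroup of index at most $J$. If $g\notin QG'$, take $QG'$. Otherwise $g=qg'$ with $q\in Q$ and $g'\in G'-Q$. The cover of $Z$ corresponding to $Q\cap G'$ has at most $Jz$ vertices, so we can choose $q$ of length at most $Jz$. Hence some $G''\le G'$ of index at most $Jz(l+Jz+1)$ contains $Q\cap G'$ but not $g'$.

Let $G'''$ be the intersection of the $Q$-conjugates of $G''$, of which there are at most $J$. Then $QG'''\cap G'=G'''$, so $QG'''$ omits $g'$, and hence $g$. Its index is at most $J(Jz(l+Jz+1))^J\le(2Jz(l+1))^{3J}$. ∎

## 3. Proof of Theorem A

Write $G_W$ for the stabilizer of a hyperplane $W$. The inductive step is the following.

**Proposition 3.1.** *There is an absolute constant $a$ with the following property. Let $G$ act with size at most $n$ on a $\theta$-thin CAT(0) cube complex $X$. Suppose that $s\ge n,\theta$, and that each $G_W$ has a subgroup of index at most $s$ that is special on $W$. Then $G$ has a subgroup that is special on $X$, of index at most $\mathrm{Tow}(\exp^{(a)}(s))$. Given a $p$-colouring as in Theorem A(2), the index is at most $\exp^{(a+2p)}(s)$.*

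*Proof of Theorem A from Proposition 3.1.* The action of $G_W$ on $W$ has size at most $dn$, and $d\le n$. So $X$ and all its iterated hyperplanes are $10d\delta$-thin, with actions of size at most $s_0=n\cdot n!+10n\delta$. In dimension $0$, the trivial subgroup is special and has index at most $s_0$. Colourings restrict to hyperplanes and $d\le p$, so $d$ applications of the proposition prove (2).

For (1), dimension $1$ is the case $p=1$, and gives the bound $s_1=\exp^{(a+2)}(s_0)$. In higher dimensions we get $s_{i+1}=\mathrm{Tow}(\exp^{(a)}(s_i))$. The numbers $u_i=\exp^{(a)}(s_i)+a+1$ satisfy
$$u_{i+1}=\mathrm{Tow}(u_i-1)+a+1\le\mathrm{Tow}(u_i).$$
Also $u_1\le\mathrm{Tow}(n+\delta+c)$ for an absolute $c$. Thus $s_d\le u_d\le\mathrm{Tow}^{(d)}(n+\delta+c)$. ∎

We now fix the data of Proposition 3.1, and assume that $X$ is not a point. A number is *controlled* if it is at most $\exp^{(a)}(s)$ for some absolute constant $a$. The letter $E$ denotes a controlled number depending only on $s$, which we enlarge a bounded number of times.

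Vertices have valence at most $2n^2$, so balls of controlled radius have controlled size, and each $G_W$ has a controlled number of generators. We will also use the following count.

> **(∗)** Let $A\le G$ stabilize a convex $Z$ with $z$ orbits of vertices, and let $r\le\theta^6$. Then $A$ has at most $Ez$ orbits of vertices in $Z^{+r}$. Moreover, the number of $(A\cap G_U)$-orbits of vertices of $Z$ within $r$ of $U$, summed over representatives $U$ of the $A$-orbits of hyperplanes, is at most $Ez$.

Indeed, the sum counts $A$-orbits of pairs consisting of a vertex of $Z$ and a hyperplane within $r$ of it.

### 3.1. Thick hyperplanes

Put $\widehat W=\mathcal N(W)^{+\theta^5}$.

**Lemma 3.2.** *There are subgroups $S_W\le G_W$ of controlled index, with $gS_Wg^{-1}=S_{gW}$ for all $g\in G$, such that:*

1. *$S_W$ is special on $\widehat W$;*
2. *if $U$ crosses $\widehat W$, $h\in S_W$ and $\operatorname{dist}(U,hU)\le\theta^2$, then $hU=U$;*
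3. *nontrivial elements of $S_W$ move every vertex of $X$ by more than $2\theta^2$.*

*Proof.* It suffices to find a normal subgroup of $G_W$ with these properties for one $W$ in each orbit. Let $Y=\mathcal N(W)\cong W\times[0,1]$. By hypothesis, some $S^0\triangleleft G_W$ of controlled index is special on $Y$. For $U$ crossing $\widehat W$, put $K_U=\mathfrak g_Y(\mathcal N(U))$. By (∗), the number of $G_W$-orbits of such $U$ is controlled, and so is the number of $(G_W\cap G_U)$-orbits of vertices of $K_U$.

Apply Lemma 1.4 to $S^0$ and each of the following, up to the action of $G_W$:

- the subcomplexes $Y\cap K_U^{+\theta^2}$ and $K_U$, with $L=S^0\cap G_U$;
- the subcomplexes $Y\cap\{y\}^{+2\theta^2}$ for $y\in Y^{(0)}$, with $L=1$.

Let $S^1$ be the intersection of all $G_W$-conjugates of the resulting subgroups. It has controlled index. By Lemma 1.4(4) and projection to $Y$, it satisfies (3), and also:

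(a) if $h\in S^1$ and $\operatorname{dist}(K_U,hK_U)\le\theta^2$, then $hU=U$.

This implies (2). We also have:

(b) if an edge $e$ of $Y$ meets $K_U$ and is dual to an $S^1$-translate of a hyperplane crossing $K_U$, then $e\subset K_U$.

Indeed, by Lemma 1.4(1)–(3), the retraction to $K_U$ maps $e$ to an edge with the same label, and fixes an endpoint of $e$. So it fixes $e$.

Now label the hyperplanes of $Y$ by their $S^1$-orbits. Apply Lemma 1.4 to $S^1$, with $P=K_U$ and $L=S^1\cap G_U$, to get $B,\rho,r$. Suppose that $V$ crosses $\widehat W$, that $h\in B$, and that $V$ and $hV$ both touch $U$. Then $K_V$ meets both $P$ and $h^{-1}P$. Following paths in $K_V$ from a vertex of $K_V\cap P$, we see from (b) that $r(K_V)\subset K_V$. For a vertex $y\in K_V\cap h^{-1}P$, this gives
$$\rho(h)^{-1}hy=r(y)\in K_V.$$
By (a), $hV=\rho(h)V$. As $\rho(h)$ stabilizes $U$, the hyperplane $hV$ crosses $U$ if and only if $V$ does.

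Let $S_W$ be the intersection of the $G_W$-conjugates of these groups $B$, for orbit representatives $U$. By (2) and the last paragraph, its orbit labelling of $\widehat W$ is special. It exchanges the sides of no hyperplane, since it preserves $Y$ and is special on $Y$. ∎

A *system* is a family $H=(H_W)$ of finite-index subgroups $H_W\le S_W$ with $gH_Wg^{-1}=H_{gW}$. Its *index* is $\max_W[G_W:H_W]$. Write $H\prec H'$ if
$$H_W\cap G_U\le H'_U\quad\text{for all hyperplanes }U,W.$$
This includes $H_W\le H'_W$.

**Lemma 3.3.** *For any controlled $l$, there are systems $H^0\prec\dots\prec H^l$ of controlled index.*

*Proof.* Let $H(M)_W$ be the intersection of all subgroups of index at most $M$ in $G_W$. For $M\ge E$ this defines a system, whose index is controlled if $M$ is. It suffices to show that $H(EM)\prec H(M)$, with $E$ independent of $M$, since we can then take $H^i=H(E^{l-i+1})$.

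Let $1\ne h\in H(EM)_W\cap G_U$. Then $h$ preserves $P=\mathfrak g_{\mathcal N(W)}(\mathcal N(U))$, so $\operatorname{dist}(U,W)\le\theta$ by Lemmas 1.2(1) and 3.2(3). Let $D\le G_U$ have index at most $M$. By (∗), the number of orbits of $L=D\cap S_W$ on $P^{(0)}$ is at most a controlled multiple of $M$. For suitable $E$, Lemma 1.4 applied to $S_W$ gives a subgroup $B$ of index at most $EM$ in $G_W$. Thus $h\in B$, and $hP=P$ forces $h\in L\le D$. ∎

### 3.2. Closing up hyperplanes

For a system $H$, an *$H$-core* consists of a subgroup $A\le G$, an $A$-cocompact convex subcomplex $Z$, and an $A$-invariant colouring of the hyperplanes within $\theta$ of $Z$, such that:

- **(C1)** nontrivial elements of $A$ move every vertex of $X$ by more than $2\theta^2$;
- **(C2)** $A\cap G_U\le H_U$ for every hyperplane $U$;
- **(C3)** distinct hyperplanes of the same colour are more than $\theta^2$ apart.

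Its *volume* is the number of $A$-orbits of vertices of $Z$.

**Lemma 3.4.** *Let $H\prec H'$, where $H$ has index at most $\iota$. Let $(A,Z)$ be an $H$-core of volume $z$, and let $\mathcal W$ be the set of hyperplanes of one given colour whose carriers meet $Z$. There is an $H'$-core $(A',Z')$, with $A\le A'$ and $Z\subset Z'$, such that:*

1. *$Z'$ contains $\mathcal N(W)$ for every $W\in\mathcal W$;*
2. *the volume is at most $E\iota z$;*
3. *the colouring extends the given one and uses at most $E$ further colours;*
4. *hyperplanes within $\theta$ of $Z$ that lie in one $A'$-orbit lie in one $A$-orbit.*

*Here $E$ does not depend on the systems or on the core.*

*Proof.* *The group and the complex:* For $W\in\mathcal W$, put $L_W=A\cap G_W\le H_W$ and $P_W=\widehat W\cap Z^{+\theta^5}$. Lemma 1.4, applied to $H_W$ acting on $\widehat W$, gives $B_W,\rho_W,r_W$. We do this for representatives of the $A$-orbits in $\mathcal W$, and translate by $A$.

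Let $A'$ be the amalgam of $A$ with the representative groups $B_W$ along the $L_W$. The $\rho_W$ combine to a retraction $\rho:A'\to A$. The group $A'$ maps to $G$, so it acts on $X$. To the vertices $gA$ and $gB_W$ of its Bass–Serre tree, assign the subcomplexes $gZ$ and $g\mathcal N(W)$. Call these subcomplexes $Y_v$.

Distinct members of $\mathcal W$ are more than $\theta^2$ apart. For $b\in B_W-L_W$, we have $bP_W\cap P_W=\emptyset$. So the gate images of $Z$ and $bZ$ in $\mathcal N(W)$ are more than $\theta^5$ apart, and hence so are $Z$ and $bZ$. Thus Lemma 1.3 applies.

Separators at different vertices of a geodesic in the tree are distinct. So an element acting hyperbolically on the tree has stable translation length at least $\theta^5-2\theta$ on $X$. Every other element is conjugate into $A$ or some $B_W$. Hence $A'$ embeds in $G$ and satisfies (C1).

Let $Z'$ be the convex hull of $\bigcup_v Y_v$. By (∗), the sum of the indices $[H_W:B_W]$ over the representatives is at most $Ez$. Lemma 1.3(3) now gives (2), after enlarging $E$. Part (1) is clear.

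*Retracting pairs of hyperplanes:* We prove the following.

**Claim.** *Let $g\in A'$. Suppose that $U$ is within $\theta^3$ of $Z$, that $V$ is within $\theta^3$ of $gZ$, and that $\operatorname{dist}(U,V)\le\theta^2$. Put $V'=\rho(g)g^{-1}V$. Then $\operatorname{dist}(U,V')\le\theta^2$, and $V'=U$ if and only if $V=U$. If $V=U$, then $g\rho(g)^{-1}\in H'_U$.*

We induct on the length of the geodesic from $A$ to $gA$; there is nothing to prove if $g\in A$. The subcomplexes along this geodesic are
$$Y_0=Z,\quad Y_1=\mathcal N(W),\quad Y_2=bZ,\quad\dots,\quad Y_l=gZ,$$
with $W\in\mathcal W$ and $b\in B_W$. Replacing $b$ by $b\rho(b)^{-1}$, we may assume that $\rho(b)=1$. Write $P=P_W$ and $r=r_W$, so that $r\circ b=r$. A hyperplane crossing both $P$ and $bP$ is stabilized by $b$. Indeed, if $e\subset bP$ is dual to it, then so is $r(e)=b^{-1}e$.

Let $K$ be the convex hull of $\mathcal N(U)\cup\mathcal N(V)$. By Lemma 1.3(2), $K^{+(\theta^3+\theta)}$ meets every $Y_i$. By the Helly property, it meets $Y_0\cap Y_1$ and $Y_1\cap Y_2$. By Lemma 1.2(3), each of these two intersections is within $2\theta^4$ of $U$ or of $V$. There are three cases.

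- *$U$ is within $2\theta^4$ of $Y_1\cap Y_2$.* Then $U$ crosses $Y_i^{+\theta^5}$ for $i=0,1,2$. So it crosses $P$ and $bP$, and $bU=U$.
- *$V$ is within $2\theta^4$ of $Y_0\cap Y_1$.* By Lemma 1.3(2), it is within $3\theta^4$ of $Y_2$. As before, $bV=V$.
- *Neither holds.* Then $U$ crosses $P$ and $V$ crosses $bP$. The distance between $U$ and $V$ is attained in $\widehat W$, and $r$ maps their carriers in $\widehat W$ into those of $U$ and $b^{-1}V$. So $\operatorname{dist}(U,b^{-1}V)\le\theta^2$. If $V=U$, then $bU=U$ as above. If $b^{-1}V=U$, then $V=U$ by Lemma 3.2(2).

In every case $\operatorname{dist}(U,b^{-1}V)\le\theta^2$, and $b^{-1}V=U$ if and only if $V=U$. When $V=U$, we have $b\in H_W\cap G_U\le H'_U$. The induction hypothesis for $b^{-1}g$, $U$ and $b^{-1}V$ now proves the Claim.

The case $V=U$ of the Claim gives (4).

*The colouring:* We first extend the given colouring to all hyperplanes within $\theta^3$ of $Z$. Each hyperplane to be added has gate image of diameter at most $\theta$ in $Z$. So it is within $\theta^2$ of only a controlled number of the others. By (C1), it is more than $\theta^2$ from its translate by any nontrivial element of $A$. We can therefore colour these $A$-orbits greedily, with a controlled number of further colours, keeping (C3).

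Call $U$ *old* if it is within $\theta^3$ of some $gZ$, with $g\in A'$, and give it the colour of $g^{-1}U$. By the Claim, this is well defined and satisfies (C3).

Call $U$ *new* if it is not old but is within $3\theta^2$ of some $Y_v$, necessarily with $v$ of the form $gB_W$. Suppose that new hyperplanes $U,V$, possibly equal, satisfy $\operatorname{dist}(U,V)\le\theta^2$ and are within $3\theta^2$ of $Y_u,Y_v$ respectively. Then $u=v$. Otherwise a translate of $Z$ occurs on the geodesic from $u$ to $v$, and Lemmas 1.3(2) and 1.2(3) put $U$ or $V$ within $4\theta^2+2\theta\le\theta^3$ of it.

In particular, a new hyperplane $U$ determines its vertex $gB_W$. For each representative $W$, enumerate the $S_W$-orbits of hyperplanes crossing $\widehat W$, using one common set of further colours of controlled size. Give $U$ the colour of the orbit of $g^{-1}U$. This is $A'$-invariant, and it satisfies (C3) by Lemma 3.2(2). By Lemma 1.3(3), every hyperplane within $\theta$ of $Z'$ is old or new. This proves (3).

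*Stabilizers:* Suppose that $1\ne g\in A'\cap G_U$. By (C1) and Lemma 1.2(1), $U$ is within $\theta$ of $Z'$. If $U$ is new, then $g$ fixes its vertex of the tree. So $g\in H_W\cap G_U\le H'_U$ for some hyperplane $W$. If $U$ is old, we may conjugate so that $U$ is within $\theta^3$ of $Z$, and hence of $gZ$. The Claim gives $g\rho(g)^{-1}\in H'_U$. Then $\rho(g)\in A\cap G_U\le H'_U$ as well. This proves (C2). ∎

### 3.3. Markings

A *marking* is a $G$-set $\mathfrak T$ of *marks*, with an equivariant assignment of a set $c(t)$ of hyperplanes to each mark $t$, such that:

- **(M1)** every hyperplane belongs to some $c(t)$;
- **(M2)** for each $t$, a hyperplane does at most one of the following: belong to $c(t)$, cross a member of $c(t)$, or osculate with a member of $c(t)$;
- **(M3)** the stabilizer of $t$ acts freely on vertices, and does not exchange the sides of any member of $c(t)$.

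Let $\mathfrak T_j(W)$ be the set of $t$ for which $c(t)$ can be reached from $W$ in at most $j$ steps between touching hyperplanes. If $U$ touches $W$, then $\mathfrak T_j(U)\subset\mathfrak T_{j+1}(W)$.

**Lemma 3.5.** *There is a controlled $E_0$ with the following property. Let $R\ge0$, and let $H^0\prec\dots\prec H^l$ be systems of index at most $\iota$, with $l\ge E_0^{R+1}$. Then there is a marking with $|\mathfrak T_j(W)|\le(E_0\iota)^{E_0^{j+1}}$ for all $W$ and all $j\le R$.*

*Proof.* Fix a hyperplane $U$. Put $A_0=H^0_U$ and $Z_0=\mathcal N(U)$, and colour hyperplanes by their $S_U$-orbits. This is an $H^1$-core, with at most $E$ colours and volume at most $2n\iota$.

Obtain $(A_j,Z_j)$ from $(A_{j-1},Z_{j-1})$ by applying Lemma 3.4 once for each colour of the latter, moving one step along the chain of systems each time. Every carrier meeting $Z_{j-1}$ then lies in $Z_j$. So $Z_j$ contains the carriers of all hyperplanes within $j$ steps of $U$. The core $(A_j,Z_j)$ has at most $E(E+1)^j$ colours and is reached after at most $(E+1)^j$ applications. Its volume is therefore at most
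$$z_j=2n\iota(E\iota)^{(E+1)^j}.$$

Put $A=A_R$. Take the cosets $gA$ as marks, with $c(gA)=gAU$. Let $\mathfrak T$ be the disjoint union of these sets of marks, over representatives $U$ of the $G$-orbits of hyperplanes. Then (M1) is clear, and (M3) follows from (C1) and (C2).

Suppose that $V$ equals or touches each of $aU$ and $a'U$, where $a,a'\in A$. By repeated use of Lemma 3.4(4), $a^{-1}V$ and $a'^{-1}V$ lie in one $A_0$-orbit. Since $A_0$ stabilizes $U$, this gives (M2).

Finally, fix a vertex $x\in\mathcal N(W)$. If $gA\in\mathfrak T_j(W)$, then the orbit $Ag^{-1}x$ meets $Z_j$. At most $n$ cosets give the same orbit, and there are at most $n$ representatives $U$. So $|\mathfrak T_j(W)|\le n^2z_j$, and $E_0=E+2n^3$ suffices. ∎

For a set $I$, let $\Delta(I)$ be the following graph. Its vertices are the pairs $(\alpha,\beta)$ of disjoint subsets of $I$ with $\alpha\ne\emptyset$. Two vertices $(\alpha,\beta),(\alpha',\beta')$ are adjacent if $\alpha\subset\beta'$ and $\alpha'\subset\beta$. Given a marking, put
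$$\lambda(V)=\big(\mathfrak T_0(V),\ \{t: V\text{ crosses a member of }c(t)\}\big).$$
This is a pair of subsets of $\mathfrak T_1(V)$. By (M1) and (M2), $\lambda$ is a special labelling of all of $X$ by $\Delta(\mathfrak T)$. It is $G$-equivariant, though not invariant. We use it to replace the chains of Lemma 3.3, whose indices grow with their length, by a single system.

**Lemma 3.6.** *There is a system $H$ of controlled index with $H\prec H$.*

*Proof.* Lemmas 3.3 and 3.5, with $R=2$, give a marking for which $|\mathfrak T_2(W)|$ is controlled. Let $S'_W$ be the pointwise stabilizer of $\mathfrak T_2(W)$ in $S_W$. It has controlled index and preserves $\lambda$ on $\mathcal N(W)$. Let $M$ be a controlled bound for the number of $S'_W$-orbits of vertices of $\mathcal N(W)$, for all $W$.

Let $C_M$ be the intersection of all subgroups of index at most $M$ in $C=C(\Delta(\mathfrak T))$. For a vertex $x\in\mathcal N(W)$, put
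$$H_W=\{h\in S'_W: w(x,hx)\in C_M\}.$$
As $C_M$ is characteristic, this is independent of $x$ and defines a system. The elements $w(x,hx)$ lie in a subgroup of $C$ with a controlled number of generators, so the index is controlled.

Let $1\ne h\in H_W\cap G_U$. Choose $x\in\mathfrak g_{\mathcal N(W)}(\mathcal N(U))$, with gate $x'\in\mathcal N(U)$. Corresponding paths in the two gate images cross the same hyperplanes, so $w(x',hx')=w(x,hx)\in C_M$. This element acts trivially on $S'_U\backslash\mathcal N(U)^{(0)}$ under the completion action. Hence $hx'=h'x'$ for some $h'\in S'_U$.

Let $V$ separate $x$ from $hx$. It crosses both carriers, so $h$ and $h'$ fix the marks in $\mathfrak T_0(V)$. By (M3), $h=h'$. Thus $h\in H_U$. ∎

Applying Lemma 3.5 to the constant chain $H\prec H\prec\cdots$ gives the estimate on which the rest of the proof depends.

**Proposition 3.7.** *There is a controlled $E$ such that, for every $R$, some marking satisfies $|\mathfrak T_j(W)|\le E^{E^{j+1}}$ for all $W$ and all $j\le R$. The number $E$ does not depend on $R$.* ∎

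### 3.4. Levels and states

Take such a marking, with $R\geq3$ to be chosen. For a vertex $x$, let $\mathfrak T(x)$ be the union of the sets $\mathfrak T_R(W)$ with $x\in\mathcal N(W)$. Put $m=\max_x|\mathfrak T(x)|$, so that $m\le E^{E^{R+2}}$. A *numbering* of a set of marks is an injection of it into $[m]=\{1,\dots,m\}$. The group $G$ acts on numberings by $(g\omega)(t)=\omega(g^{-1}t)$.

**Lemma 3.8.** *For suitable controlled $k$ and $R\ge k+3$, there is a $G$-invariant* level *function $\ell(W,\omega)\in[k]$, defined for numberings $\omega$ of $\mathfrak T_3(W)$, with the following property. If $U$ crosses $W$ and $\omega$ numbers $\mathfrak T_3(U)\cup\mathfrak T_3(W)$, then $\ell(U,\omega)\ne\ell(W,\omega)$. Given a $p$-colouring, we can take $k\le p$.*

*Proof.* A given colouring uses at most $n$ colours and can serve as the level function. In general, we construct functions $\ell_j$ for $0\le j\le3$. The value $\ell_j(W,\omega)$ will be a binary string of length $b_j$ that depends only on $\omega|_{\mathfrak T_j(W)}$, and crossing hyperplanes will receive different strings.

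Let $\ell_0(W,\omega)$ encode $\min\omega(\mathfrak T_0(W))$; this works by (M2). Given $\ell_j$, record for each $U$ crossing $W$ the first position $i$ at which the strings of $U$ and $W$ differ, together with the $i$-th digit of the string of $W$. Let $\ell_{j+1}(W,\omega)$ encode the set of recorded pairs. The pair that $W$ records for $U$ is not in the set of $U$. So crossing hyperplanes again receive different values.

For fixed $\omega$, the value $\ell_j(U,\omega)$ on hyperplanes $U$ crossing $W$ is constant on orbits of the pointwise stabilizer of $\mathfrak T_{j+1}(W)$ in $G_W$. For $j\le2$, the number of these orbits has a controlled bound $E_1$ independent of $R$, by Proposition 3.7. So $\ell_{j+1}$ has at most $(2b_j+1)^{E_1}$ possible values.

Consequently, for a controlled $F\ge2^{10}$ independent of $R$, we can arrange that $2\le b_0\le F^{2R}$ and $2\le b_{j+1}\le F\log_2b_j$. Choose $R=2^{F^3}$. Then
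$$b_1\le R^2,\qquad b_2\le2F^4,\qquad b_3\le F^2.$$
So $\ell=\ell_3$ and $k=2^{F^2}\le R-3$ will do. ∎

Now $R$ and $m$ are controlled. Let $\omega$ number $\mathfrak T_R(W)$. Consider the sequences $W=U_0,\dots,U_i$, with $i\ge0$, in which consecutive hyperplanes cross and levels strictly decrease. Let $I(W,\omega)$ be the union of the sets $\mathfrak T_4(U_i)$ over all such sequences. Since $i<k$, it lies in $\mathfrak T_R(W)$. The *$W$-state* of $\omega$ is the restriction $\tau=\omega|_{I(W,\omega)}$.

The numbering of $\mathfrak T_4(U)$ determines the levels of $U$ and of all hyperplanes crossing $U$. This gives the following.

- **(S1)** Every numbering of $\mathfrak T_R(W)$ that extends $\tau$ has $W$-state $\tau$.
- **(S2)** If $U$ equals or crosses $W$, then $\tau$ determines the level of $U$ and its *label* $\omega(\lambda(U))\in\Delta([m])$.
- **(S3)** If $U$ crosses $W$ and has lower level, then $\tau$ determines the $U$-state.

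Pad each $\mathfrak T(x)$ to a set of size $m$, using the first $m-|\mathfrak T(x)|$ symbols from a fixed list on which $G$ acts trivially. Let $\Omega_x$ be the set of bijections from the padded set to $[m]$. By (M3), $G$ acts freely on $\bigsqcup_x\Omega_x$. By (S1):

- **(S4)** For every vertex $x\in\mathcal N(W)$, exactly $(m-|\operatorname{dom}\tau|)!$ elements of $\Omega_x$ have $W$-state $\tau$.

This count is the same on the two sides of $W$. It solves the gluing equations for which Agol uses an invariant measure.

### 3.5. Gluing

For $0\le j\le k$, a *$j$-partial cover* is a $G$-invariant graph $\Gamma$ mapping to $X^{(1)}$ as follows. Its vertices over $x$ form the set $\Omega_x\times D$, where $D$ is a fixed nonempty finite set with trivial action. Levels, states and labels at a vertex of $\Gamma$ are read from the first coordinate. We require:

- **(G1)** The edges over an edge $xy$ dual to $W$ form a perfect matching between the vertices over $x$ and the vertices over $y$ at which $W$ has level greater than $j$. Matched vertices have the same $W$-state.
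- **(G2)** If $f$ lies over a corner of a square, and both hyperplanes of the square have level greater than $j$ at $f$, then the boundary of the square lifts to a 4-cycle through $f$.

The graph with vertex set $\bigsqcup_x\Omega_x$ and no edges is a $k$-partial cover, with at most $n\cdot m!$ orbits of vertices.

**Lemma 3.9.** *If $j\ge1$ and there is a $j$-partial cover with $v$ orbits of vertices, then there is a $(j-1)$-partial cover with at most $v\cdot v!$ orbits of vertices.*

*Proof.* *Passing to a cover:* Give each edge of $\Gamma$ the label of the hyperplane below it. By (S2), this is well defined, and opposite edges of the 4-cycles in (G2) have equal labels. Numberings are injective and $\lambda$ is special. So the edges at a vertex have distinct labels, and two of them have adjacent labels exactly when they lie over a corner of a square. Hence $\Gamma$ is square-complete.

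The completion action of $C(\Delta([m]))$ commutes with $G$. Let $Q$ be the induced permutation group of $G\backslash\Gamma^{(0)}$, so that $|Q|\le v!$. Form a graph $\Gamma'$ on $\Gamma^{(0)}\times Q$ by joining $(f,q)$ to $(f',qa)$ whenever $ff'$ is an edge labelled $a$. With $G$ acting trivially on $Q$, this is again a $j$-partial cover. We add the edges of level $j$ to it.

*The two sides of a hyperplane:* Let $\tau$ be a $W$-state in which $W$ has level $j$. No hyperplane crossing $W$ has level $j$ under $\tau$. Delete from $W^{(1)}$ the edges dual to hyperplanes of level less than $j$, and let $\Pi$ be a component of what remains. It is the 1-skeleton of a convex subcomplex of $W$. Let $\Pi^+$ and $\Pi^-$ be its copies on the two sides of $\mathcal N(W)$.

The edges of $\Pi^\pm$ are dual to hyperplanes that cross $W$ and have higher level. By (G1) and (S3), the vertices of $\Gamma'$ over $\Pi^\pm$ with $W$-state $\tau$ span a covering graph of $\Pi^\pm$. By (G2), this covering is trivial. Let $\Sigma^\pm$ be its set of sheets. By (S4), $|\Sigma^+|=|\Sigma^-|$.

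*Comparing the two sides:* Let $T\le G$ be the stabilizer of the triple $(W,\tau,\Pi)$. Since $\tau$ is injective, $T$ fixes every mark in its domain. By (M3), $T$ preserves the sides of $W$, so it acts on $\Sigma^+$ and on $\Sigma^-$.

Fix a vertex $x\in\Pi^+$. For $h\in T$, let $w(h)$ be the product of the labels that $\tau$ assigns along a path in $\Pi^+$ from $x$ to $hx$. This defines a homomorphism $T\to Q$; let $T_0$ be its kernel. The opposite vertex in $\Pi^-$ gives the same homomorphism.

We claim that every sheet has stabilizer exactly $T_0$. If a sheet passes through $(f,q)$ over $x$, then it passes through $(f\cdot w(h),qw(h))$ over $hx$. So $h$ stabilizes it if and only if this vertex is $(hf,q)$, and this forces $h\in T_0$.

Conversely, let $h\in T_0$. By the definition of $Q$, we have $f\cdot w(h)=gf$ for some $g\in G$, and $gx=hx$. The numberings at $f$ and at $gf$ both extend $\tau$, so $g$ fixes every mark in the domain of $\tau$. So does $h$. By (M3), $g=h$. The same argument applies to $\Sigma^-$, and the claim follows.

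*Adding the edges:* The sets $\Sigma^\pm$ are thus free $T/T_0$-sets of the same finite size. Choose a $T$-equivariant bijection between them, and join corresponding sheets over each edge from $\Pi^+$ to $\Pi^-$. Do this for one triple $(W,\tau,\Pi)$ in each $G$-orbit, and translate by $G$.

An edge dual to $W$, together with a vertex over one of its ends at which $W$ has level $j$, determines a unique triple. So (G1) holds for $j-1$. Each new case of (G2) involves one hyperplane of level $j$ and one of higher level. These squares close up because we joined whole sheets. ∎

*Proof of Proposition 3.1.* We have $v\cdot v!\le\exp^{(2)}(v)$. So $k$ applications of Lemma 3.9 give a $0$-partial cover with at most $\exp^{(2k)}(n\cdot m!)$ orbits of vertices. It is a covering of $X^{(1)}$ in which the boundaries of all squares lift to closed paths. Hence each component maps isomorphically to $X^{(1)}$.

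Let $G'$ be the stabilizer of a component. Its index is at most the degree of the covering, so
$$[G:G']\le n\exp^{(2k)}(n\cdot m!).$$
It acts freely on vertices, and the edge labels of the component give a $G'$-invariant special labelling of $X$. For each $W$, (G1) shows that the numbering of $\mathfrak T_0(W)$ is the same at all vertices of the component over $\mathcal N(W)$. So $G'\cap G_W$ fixes these marks, and by (M3) it preserves the sides of $W$. Thus $G'$ is special on $X$.

Since $k$ and $m$ are controlled, the index is at most $\mathrm{Tow}(\exp^{(a)}(s))$ for an absolute $a$. When $k\le p$, it is at most $\exp^{(a+2p)}(s)$. This proves the proposition, and with it Theorem A. ∎
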